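\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\rs}{\mathrm s}
\newcommand{\rv}{\mathrm v}

\begin{document}
\title{Vanishing Slip Limit of a Stokes Drop in Three Dimensions:\\ Convergence to the Cox--Voinov Law}
\author{Claude}
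\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a viscous drop on a flat solid in three space dimensions. The liquid obeys the Stokes equations with surface tension, a Navier slip condition with slip length $\eps$, and a fixed contact angle in $(0,\pi)$. Formal asymptotics predict that, on the time scale $|\ln\eps|$, the drop has constant mean curvature and its contact line moves by the Cox--Voinov law. We prove that every smooth and stable motion of this kind is the limit of exact solutions as $\eps\to0$, on its whole time interval and with an error of order $1/|\ln\eps|$. These solutions have the predicted logarithmic slope between the slip length and the size of the drop. No symmetry is assumed, neither the angles nor the rescaled speed need be small, and the contact line may advance and recede. The proof combines an approximate solution built from wedge flows with a weighted spectral estimate for the second variation of the capillary energy.
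\end{abstract}

\section{Introduction and Overview}

When a liquid spreads on a solid, the no-slip condition cannot hold up to the contact line. Huh and Scriven \cite{HS} computed the flow in a moving wedge and found that its dissipation diverges logarithmically. The most common remedy allows the liquid to slip on a microscopic length $\eps$. Since $\eps$ is smaller than a drop by many orders of magnitude, one needs an effective description for $\eps\to0$. The asymptotic analysis of Voinov \cite{V}, Hocking and Rivers \cite{HR} and Cox \cite{C} predicts that the inclination $\vartheta$ of the free surface at distance $d\gg\eps$ from the contact line satisfies
\begin{equation}\label{eq:cox}
G(\vartheta)\approx G(\theta_Y)+\mathrm{Ca}\,\ln\frac d\eps,\qquad G(\vartheta):=\int_0^\vartheta\frac{\varphi-\sin\varphi\cos\varphi}{2\sin\varphi}\,d\varphi .
\end{equation}
Here $\theta_Y$ is the microscopic contact angle and $\mathrm{Ca}$ is the dimensionless speed of the contact line. This \emph{Cox--Voinov law} is the basis of the hydrodynamic theory of wetting, see \cite{Bonn}.

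To our knowledge, the rigorous results on \eqref{eq:cox} and on its counterpart for $\theta_Y=0$, Tanner's law, all concern the thin-film approximation in one space dimension. Giacomelli and Otto \cite{GO} obtained the scaling of the spreading rate, Delgadino and Mellet \cite{DM} studied the quasi-static limit, and travelling waves were analyzed in \cite{GGO,GW}. Without this approximation even the existence theory for fixed $\eps$ is incomplete. Stationary problems were treated in \cite{So}, the angle $\pi/2$ in \cite{Sch}, and a planar model with friction at the contact point in \cite{GT}. Recently Guo, Tice and Yang \cite{GTY} proved a priori estimates near equilibrium for the latter model in three dimensions. For a fixed angle, Gnann, Kn\"upfer, Lam, Masmoudi and Sauer \cite{GKLMS} proved local well-posedness of the planar Stokes problem near a wedge of small opening, on the scale of the slip length. They leave open the intermediate range in which \eqref{eq:cox} is expected. In this paper we derive \eqref{eq:cox}, and the resulting law of motion, from the time dependent Stokes problem in three dimensions.

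Let $\Omega^\eps_t\subset\R^3_+=\{X_3>0\}$ be the drop, $\Sigma_t^\eps$ its free surface, $B_t^\eps$ its base, $\Gamma_t^\eps$ the contact line and $\mathbf n$ the outer normal. We fix $\theta_Y\in(0,\pi)$, put
\[ L:=\ln(1/\eps),\qquad \mathbf T:=2D_s\bu-p\mathbf I,\qquad D_s\bu:=\tfrac12(\nabla\bu+\nabla\bu^T), \]
and consider the system
\begin{align}
-\Delta\bu+\nabla p=0,\quad \dv\bu&=0&&\text{in }\Omega_t^\eps,\label{eq:S1}\\
\mathbf T\mathbf n=-LH^\eps\mathbf n,\quad V_{\Sigma_t^\eps}&=\bu\cdot\mathbf n&&\text{on }\Sigma_t^\eps,\\
\bu\cdot\mathbf e_3=0,\quad \bu+\eps(\mathbf T\mathbf n)_{\tan}&=0&&\text{on }B_t^\eps,\label{eq:S3}\\
\mathbf n_{\Sigma^\eps_t}\cdot\mathbf e_3&=\cos\theta_Y&&\text{on }\Gamma_t^\eps.\label{eq:S4}
\end{align}
Here $H^\eps$ is the sum of the principal curvatures, positive for spheres, and $V_{\Sigma^\eps_t}$ is the normal velocity. The factor $L$ only fixes the unit of time: for unit viscosity and surface tension, the physical time is $Lt$ and the physical velocity is $\bu/L$. By a \emph{solution} we mean that the free surfaces are $C^1$ in space and time up to the contact line, that $(\bu,p)(t)\in H^1\times L^2$ with $\bu$ continuous on the closed drop, that \eqref{eq:S1}--\eqref{eq:S3} hold classically away from the contact line, and that \eqref{eq:S4} holds pointwise.

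The limit problem asks for drops $\Omega_t$ of constant volume, with free surface $\Sigma_t$ and contact line $\Gamma_t$, such that
\begin{align}
H_{\Sigma_t}&=H(t)&&\text{on }\Sigma_t,\label{eq:Q1}\\
V&=G(\theta)-G(\theta_Y)&&\text{on }\Gamma_t.\label{eq:Q2}
\end{align}
Here $\theta$ is the contact angle of $\Omega_t$, which varies along $\Gamma_t$, and $V$ is the velocity of $\Gamma_t$ in the direction of its outer normal $\bnu$ in the plane $\{X_3=0\}$. We take a smooth solution of this problem as given.

\begin{assumption}\label{ass}
Let $\Omega$ be the upper half of the unit ball. The sets $\Omega_t=Y_t(\Omega)$, $t\in[0,T_0]$, have constant volume and solve \eqref{eq:Q1}--\eqref{eq:Q2}, where $(Y_t)$ is a smooth family of orientation preserving diffeomorphisms of $\overline{\R^3_+}$. Each $\Sigma_t$ is strictly stable for fixed boundary and volume, that is,
\begin{equation}\label{eq:stab}
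\int_{\Sigma_t}|\nabla f|^2-|\mathrm{II}|^2f^2>0\qquad\text{for all }f\in H^1_0(\Sigma_t)\setminus\{0\}\text{ with }\int_{\Sigma_t}f=0,
\end{equation}
where $\mathrm{II}$ is the second fundamental form.
\end{assumption}

The assumption implies $0<\theta<\pi$. Condition \eqref{eq:stab} holds whenever $\mathbf n\cdot\mathbf e_3>0$ on $\overline{\Sigma_t}$, since this function is a Jacobi field. It also holds for every spherical cap, as one sees by extending $f$ by zero to the sphere, and hence near every cap. Our main result is the following.

\begin{thm}\label{Main}
Let Assumption \ref{ass} hold and let $n\geq1$ be an integer. There are $\eps_0,d_0,C>0$ such that for every $\eps\in(0,\eps_0)$ the system \eqref{eq:S1}--\eqref{eq:S4} has a solution on $[0,T_0]$ with $|\Omega_t^\eps|=|\Omega_t|$ and the following properties.
\begin{enumerate}
\item There are parametrizations $\gamma^\eps(t,\cdot)$ of $\Gamma_t^\eps$ and $\gamma(t,\cdot)$ of $\Gamma_t$ over the circle $\mathbb T^1$, with $\gamma$ regular and independent of $\eps$, such that
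\begin{equation}\label{eq:main1}
\|\gamma^\eps-\gamma\|_{C^n([0,T_0]\times\mathbb T^1)}+\sup_{t\in[0,T_0]}\operatorname{dist}_{\mathrm{Hausdorff}}(\Sigma_t^\eps,\Sigma_t)\le \frac C{|\ln\eps|}.
\end{equation}
\item Let $X\in\Sigma_t^\eps$ have distance $d\in[\eps,d_0]$ from $\Gamma_t^\eps$. Let $\vartheta^\eps:=\arccos(\mathbf n(X)\cdot\mathbf e_3)$, and let $V^\eps$ be the normal velocity of $\Gamma_t^\eps$ at a point nearest to $X$. Then
\begin{equation}\label{eq:main2}
\Big|G(\vartheta^\eps)-G(\theta_Y)-\frac{V^\eps}{|\ln\eps|}\ln\frac d\eps\Big|\le C\Big(\frac1{|\ln\eps|}+d\Big).
\end{equation}
\end{enumerate}
\end{thm}

Since $\mathrm{Ca}=V^\eps/L$, estimate \eqref{eq:main2} is the law \eqref{eq:cox}. The error $1/L$ has the order of the first correction in the formal expansion of \cite{C}. Existence of the solutions is part of the assertion. Their initial drops are well prepared: they are produced by the proof, and we make no claim about other initial data or about uniqueness.

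We construct an approximate solution and control the error by a lower bound for the second variation of the energy. This scheme comes from the theory of sharp interface limits \cite{dMS,Ch,ABC}. As in its versions for phase fields coupled to Stokes flow \cite{AL,AM}, we keep a coercive part in the spectral estimate and split off the part of the velocity error that is linear in the error of the interface. Our approximate solution is the slowly varying wedge of \cite{V,C}.

The main difficulty is that all of the roughly $L$ dyadic scales between $\eps$ and $1$ contribute equally. A change of slope changes the viscous resistance on each of them. This produces a non-symmetric term in the linearization that is as large as the principal part. We compute this term up to small errors by differentiating the wedge flow with respect to the shape of the wedge. It then cancels if the test function is multiplied by a weight $\omega$ that varies slowly with the logarithm of the distance to the contact line. We also use Kaplan's hidden coercivity \cite{K} and Widman's hole-filling argument \cite{W}. The Piola transformation is applied to contact points in \cite{GKLMS}, and derivatives along the contact line are combined with estimates on cross-sections in \cite{GTY}.

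Section \ref{sec:pre} contains the transformation to a fixed domain, the function spaces, the wedge flows and an elliptic estimate. In Section \ref{sec:proof} we construct the approximate solutions, prove the spectral estimate, solve the linearized problem uniformly in $\eps$, and deduce Theorem \ref{Main}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\eps$ is small, and $f\lesssim g$ means $f\le Cg$ with $C$ independent of $\eps$. We write $\bn f:=(f,\nabla f)$.

\subsection{Geometric Background}

Let $\Sigma$, $B$ and $\Gamma$ be the spherical face, the flat face and the edge of the half ball $\Omega$. For $X\neq0$ put $\xi=X/|X|$, $x=(1-|X|^3)/3$, $z=\xi_3$, and let $y\in\mathbb T^1$ be the azimuth. Then $dX=dx\,dy\,dz$, the area element of $\Sigma$ is $dy\,dz$, and $\Omega=\{x>0,\,z>0\}$ near $\Gamma$. There we compute in these coordinates and write $\bw=w^x\partial_x+w^y\partial_y+w^z\partial_z$. The outer normal component on $\Sigma$ is $w^n=-w^x$. Velocities and test fields are always tangent to $B$.

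We extend $Y$ smoothly to a compact interval $J$ with $[0,T_0]$ in its interior. This defines $\theta,V,\bnu$ for $t\in J$. After composing $Y_t$ with diffeomorphisms that preserve $\Omega$, we may assume that $\det\nabla Y=1$ for $|x|\le x_0$, with some $x_0\in(0,\frac14)$, and that
\begin{equation}\label{eq:Y}
\partial_tY=V\bnu,\qquad\partial_xY=-m\bnu,\qquad\partial_zY=l(\mathbf e_3-\cot\theta\,\bnu)\qquad\text{on }\Gamma
\end{equation}
with smooth $m,l>0$. Indeed, we first reparametrize $\Gamma$ so that $\partial_tY$ is normal to $\Gamma_t$. A shear $y\mapsto y+\beta_1x+\beta_2z$ near $\Gamma$ then makes $\partial_xY$ and $\partial_zY$ normal to $\Gamma_t$. Finally we normalize the Jacobian by reparametrizing the rays $\xi=\mathrm{const}$, keeping $\Sigma$ fixed. Note that $|\partial_yY|\,ml=1$ on $\Gamma$.

Let $\psi$ be supported in $\{x<x_0/2\}$, with $|\psi|+|\partial_x\psi|$ small, and let $\phi=\psi|_\Sigma$. We parametrize a drop by
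\[ \Phi_\psi(x,\xi):=Y_t(x-\psi(x,\xi),\xi). \]
The drop depends only on $\phi$, and its volume is $|\Omega_t|+\int_\Sigma\phi$. Let $\mathbf N$ be the outer normal of its free surface, multiplied by the area element. The area of the free surface minus $\cos\theta_Y$ times the wetted area equals
\[ \int_\Sigma W(t,\xi,\bn\phi),\qquad W:=|\mathbf N|-\cos\theta_Y\,\mathbf N\cdot\mathbf e_3 . \]
The vector $\mathbf N$ is an injective affine function of $\nabla\phi$ with $\mathbf N\cdot\partial_xY=-1$. So the Hessian of $W$ in $\nabla\phi$ is positive definite. Primes on $W$ denote derivatives in $\bn\phi$, and $W'=(W^0,W^y,W^z)$ near $\Gamma$. If $\phi$ is smooth and $H_\phi$ is the mean curvature of the free surface, then
\begin{equation}\label{eq:firstvar}
\int_\Sigma W'(\bn\phi)\cdot\bn\zeta=\int_\Sigma H_\phi\zeta-\int_\Gamma W^z\zeta .
\end{equation}
On $\Gamma$ the derivative of $\mathbf N$ with respect to $\partial_z\phi$ is vertical. Hence $W^z|_\Gamma$ is a non-zero multiple of $\mathbf n\cdot\mathbf e_3-\cos\theta_Y$.

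We transform velocities and test fields by $\bu\circ\Phi_\psi=P\bv$, where $P:=\nabla\Phi_\psi/|\det\nabla\Phi_\psi|$, and put $q=p\circ\Phi_\psi$. This preserves fluxes. Let $(\cdot,\cdot)$, $(\cdot,\cdot)_\Sigma$, $(\cdot,\cdot)_B$ denote the $L^2$ products over $\Omega$, $\Sigma$, $B$, \emph{including integration in time}. The dissipation form $\int2D_s\bu:D_s\bu'+\eps^{-1}\int_{\mathrm{base}}\bu\cdot\bu'$ becomes
\begin{equation}\label{eq:a}
a_\psi(\bv,\bw)=\big(\mathsf c\,\nabla(P\bv),\nabla(P\bw)\big)+\eps^{-1}(\mathsf c_B\bv,\bw)_B,
\end{equation}
where $\mathsf c,\mathsf c_B,P$ are smooth functions of $(t,X,\bn\psi)$. The weak form of \eqref{eq:S1}--\eqref{eq:S4} is
\begin{equation}\label{eq:weak}
\begin{gathered}
a_\psi(\bv,\bw)-(q,\dv\bw)+L\big(W'(\bn\phi),\bn w^n\big)_\Sigma=0\quad\text{for all }\bw,\\
\dv\bv=0,\qquad v^n=\partial_t\phi+K(\psi)|_\Sigma .
\end{gathered}
\end{equation}
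Here $K(\psi):=-c^x-\mathbf c^{\tan}\cdot\nabla_\xi\psi$, and the components of $\mathbf c:=(\nabla Y)^{-1}\partial_tY=c^x\partial_x+\mathbf c^{\tan}$ are evaluated at $(x-\psi,\xi)$. By \eqref{eq:Y},
\begin{equation}\label{eq:c}
\mathbf c^{\tan}=0,\qquad -c^x=j:=V/m\qquad\text{on }\Gamma .
\end{equation}
The field $\mathbf c$ is tangent to the wall and divergence free for $|x|\le x_0$. Therefore its flux $\int_\Sigma K(\psi)$ through the surface $\{x=-\phi\}$ does not depend on $\psi$. For $t\in[0,T_0]$ it equals $\frac d{dt}|\Omega_t|=0$.

It is convenient to let time run through a circle $\mathbb S\supset[0,T_0]$ of length $T_0+1$. We fix a smooth map $\mathbb S\to J$ that is the identity on $[0,T_0]$. Every coefficient built from $Y$, including those that contain time derivatives, is first computed on $J$ and then composed with this map.

\subsection{Function Spaces}

Let $\delta\in(0,\frac14]$ be a small number, which is fixed in Subsections \ref{sec:reg} and \ref{sec:end}. We put
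\[ \rho:=\min\{\sqrt{x^2+z^2},\tfrac14\},\qquad r:=\sqrt{\rho^2+\eps^2},\qquad\eta:=L^{-1}+r^\delta+(\eps/r)^\delta . \]
The weight $\eta$ measures the error of our approximation. Its main property is that \emph{its values at the dyadic radii $r\in[\eps,1]$ have a bounded sum}. Let $\Omega(R)$ and $\Sigma(R)$ be the parts of $\Omega$ and $\Sigma$ where $\rho<R$, and let $\Omega'(R):=\Omega(R)\setminus\Omega(R/2)$. We fix $\rho_0=x_0/8$ and a smooth cut-off function $\chi$ with $\chi=1$ on $[0,\rho_0]$ and $\chi=0$ on $[2\rho_0,\infty)$.

Let $Z$ stand for $\partial_t$ and a finite set of generators of the smooth vector fields on $\overline\Omega$ that are tangent to $\Sigma$ and $B$. Near $\Gamma$ these are $x\partial_x,\partial_y,z\partial_z$. We write $f=\cO(g)$ if $|Z^\alpha f|\le C_\alpha g$ for all $\alpha$, uniformly in $\eps$. A function on $\Omega$ or $\Sigma$ is called \emph{slow} if $f=\cO(1)$ and $\nabla f=\cO(\eta/r)$.

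We denote the norm of $L^2(\mathbb S\times D)$ by $\|\cdot\|_D$, omitting $D=\Omega$, and that of $L^2(\mathbb S;H^{1/2}(\Sigma))$ by $|\cdot|_{1/2}$. Velocities and slopes are measured by
\begin{align*}
\|\bw\|_\rv&:=\|\nabla\bw\|+\eps^{-1/2}\|\bw\|_B,&
\|f\|_\rs&:=\|\nabla f\|+\sup_{\eps\le R\le1}R^{-1}\|f\|_{\Omega(R)},\\
|g|_\rs&:=|g|_{1/2}+\sup_{\eps\le R\le1}R^{-1/2}\|g\|_{\Sigma(R)},&
|g|_\kappa&:=|g|_\rs+\|\Lambda_\kappa^{1/2}g\|_\Sigma ,
\end{align*}
where $\Lambda_\kappa:=\kappa+|D_t|$ and $\kappa\ge1$. The dual norm of $\|\cdot\|_\rv$ is $\|\cdot\|_{\rv'}$. We have $|g|_\rs\lesssim\|\bn g\|_\Sigma$ and
\begin{align}
\|\bw/r\|+\|\bw/\sqrt r\|_{\partial\Omega}+\|\bw\|_\rs&\lesssim\|\bw\|_\rv,\label{eq:hardy}\\
\|\sqrt\eta f/r\|+\|\sqrt{\eta/r}\,f\|_{\partial\Omega}+|f|_\rs&\lesssim\|f\|_\rs,\label{eq:sum}\\
\|f\|_{\Omega(R)}&\lesssim\sqrt{\eps R}\,\|f\|_\rs\qquad(R\le\eps).\label{eq:L4}
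\end{align}
For \eqref{eq:hardy}, apply Poincar\'e's inequality on the arcs $\rho=\mathrm{const}$, starting from $B$, and use $\rho/r^2\le\min\{1/\eps,1/\rho\}$. The boundary terms and \eqref{eq:sum} follow by summing scaled trace inequalities over dyadic shells. Estimate \eqref{eq:L4} follows from $H^1\subset L^4$ on the cross-sections of $\Omega(\eps)$. We often use \eqref{eq:sum} together with $\eta\ge1/L$ or $\eta\ge\eps/r$.

We need three operators. The first is an extension from $\Sigma$. Near $\Gamma$ let
\[ \cE_{\mathsf k}g(x,y,z):=\int\mathsf k(y',z')\,g(y+xy',z+xz')\,dy'dz',\qquad\mathsf k\in C_c^\infty((-1,1)\times(1,2)). \]
We fix a kernel of integral one and use the same formula in charts covering the rest of $\Sigma$. A partition of unity and a cut-off in $x$ give an extension operator $\cE$ with values supported in $\{x<x_0/2\}$. An \emph{averaging operator} is an operator of this form whose kernel has any integral and may depend smoothly on $(x,\xi)$. Then $\bn\cE\phi$ is an averaging operator applied to $\bn\phi$. Commutators of averaging operators with $Z$ are averaging operators, because $x\nabla g(y+xy',z+xz')$ is a gradient in $(y',z')$. These operators map $H^{1/2}(\Sigma)$ to $H^1(\Omega)$, and near $\Gamma$ they only use values of $g$ at heights between $\rho$ and $3\rho$. Hence
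\begin{equation}\label{eq:ext}
\|\cE g\|_\rs\lesssim|g|_\rs,\qquad\|\bn\cE\phi\|_\rs\lesssim|\bn\phi|_\rs,
\end{equation}
also with $Z$-derivatives on both sides, and $\cE$ preserves slow functions. By \eqref{eq:hardy}, \eqref{eq:sum} and \eqref{eq:ext}, slow functions are bounded multipliers for all four norms above, uniformly in $\kappa$.

The second operator lifts normal components:
\[ \mathcal Jf:=-\chi(x)\,\frac{z+\eps}{x+z+\eps}\,f\,\partial_x,\qquad(\mathcal Jf)^n=f|_\Sigma . \]
The fraction has gradient $\cO(1/r)$ and is $\cO(\eps/r)$ on $B$. Summing over dyadic shells we get, for $i\in\{0,1\}$,
\begin{equation}\label{eq:lift}
\|\mathcal Jf\|_\rv\lesssim\|\nabla f\|+\|f/r\|\lesssim\sqrt L\|f\|_\rs,\qquad
\|\eta^{i/2}\mathcal J\cE\zeta\|_\rv\lesssim|\zeta|_{1/2}+\|\eta^{i/2}\zeta/\sqrt r\|_\Sigma .
\end{equation}

The third operator inverts the divergence. Fix a smooth $\psi_*$, supported in $\{x<x_0/2,\ z>\frac12\}$, with $\int_\Sigma\psi_*=1$. Adding a multiple of $-\psi_*\partial_x$ to Bogovskii's operator \cite[Section III.3]{Ga}, we obtain $\mathcal B$ with
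\[ \dv\mathcal Bh=h,\qquad\mathcal Bh|_B=0,\qquad(\mathcal Bh)^n=\psi_*\int_\Omega h,\qquad\|\mathcal Bh\|_\rv\lesssim\|h\|. \]

For the nonlinear terms we need derivatives, and some decay below the slip length. Fix $k\ge\max\{8,n+2\}$. For any norm we put $\|\cdot\|^{(k)}:=\sum_{|\alpha|\le k}\|Z^\alpha\cdot\|$, where $Z$ acts on functionals by transposition. Let
\[ [h]:=\sup_{R\le\eps}(\eps/R)^\delta\|h\|_{\Omega(R)} . \]
For a functional $F$, let $[F]$ be the best constant in $|F(\bw)|\le[F](R/\eps)^\delta\|\nabla\bw\|$ for $R\le\eps$ and $\bw$ vanishing outside $\Omega(R)$. We define spaces by the norms
\begin{gather*}
\|h\|_{\mathcal L}:=\|h\|^{(k)}+[h],\qquad\|f\|_{\mathcal S}:=\|f\|_\rs^{(k)}+[\nabla f],\qquad\|\bv\|_{\mathcal V}:=\|\bv\|_\rv^{(k)}+[\nabla\bv],\\
\|F\|_{\mathcal F}:=\|F\|_{\rv'}^{(k)}+[F],\qquad\|g\|_{\mathcal G}:=|g|_\kappa^{(k)}+[\nabla\cE g].
\end{gather*}
Slow functions are bounded in $\mathcal S$ or $\mathcal G$. Moreover $\|\bv\|_{\mathcal S}\lesssim\|\bv\|_{\mathcal V}$ and $\|\mathcal Jf\|_{\mathcal V}\lesssim\sqrt L\|f\|_{\mathcal S}$.

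\begin{lem}\label{lem:dual}
For every kernel $\mathsf k$ and $R\le\eps$,
\begin{equation}\label{eq:dual}
\|\nabla\cE_{\mathsf k}g\|_{\Omega(R)}\lesssim\sup_f\big(|(g,\partial_yf)_\Sigma|+|(g,\partial_zf)_\Sigma|\big),
\end{equation}
where $f$ runs through the smooth functions with $\|\nabla f\|\le1$ that vanish near $\overline B$ and for $\rho\ge6R$. In particular, $[\nabla\cE_{\mathsf k}(g|_\Sigma)]\lesssim[\nabla g]+\|\nabla g\|$ for functions $g$ on $\Omega$, and $\|\bn\cE\phi\|_{\mathcal S}\lesssim\|\bn\phi\|_{\mathcal G}$.
\end{lem}

\begin{proof}
Let $h\in C_c^\infty(\mathbb S\times\Omega(R))$. For every coordinate derivative $\partial$ we have $(\partial\cE_{\mathsf k}g,h)=(\nabla g,\zeta)_\Sigma$ with $\zeta=\int_0^R\mathsf k'_x*h(x,\cdot)\,dx$. Here $\mathsf k'$ is a vector-valued kernel and $\mathsf k'_x=x^{-2}\mathsf k'(\cdot/x)$. The function $\zeta$ is supported in $\{0<z<3R\}$, and Plancherel's theorem gives $\|\zeta\|_{L^2\dot H^{1/2}}+R^{-1/2}\|\zeta\|_\Sigma\lesssim\|h\|$ on $\mathbb T^1\times\R$. We extend $\zeta$ by convolution at scale $x$ with a kernel of integral one, which moves the support towards larger $z$, and cut off at $x=R$. The components of this extension have the support required of $f$, and their gradients are bounded by $C\|h\|$. This proves \eqref{eq:dual}.

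If $g$ is defined on $\Omega$, then $(g,\partial_if)_\Sigma=(\partial_ig,\partial_xf)-(\partial_xg,\partial_if)$ for $i\in\{y,z\}$. This gives the second claim. The third follows by applying it to $g=\cE\bn\phi$ and using \eqref{eq:ext}.
\end{proof}

\begin{lem}\label{lem:prod}
The following statements hold with bounds independent of $\eps$.
\begin{enumerate}
\item If $f\in\mathcal S$ and $|\beta|\le k-3$, then $Z^\beta f$ is bounded and continuous on $\mathbb S\times\overline\Omega$.
\item $\mathcal S$ and $\mathcal G$ are algebras, and $\mathcal S$ acts by multiplication on $\mathcal L$ and $\mathcal V$. Composition with a smooth function of $(t,X,f)$ is a smooth map on $\mathcal S$ and on $\mathcal G$, whose derivatives are bounded on bounded sets.
\item For $h,h'\in\mathcal L$ and $\bv\in\mathcal V$, the functionals $(h,\nabla\bw)$, $(hh',\bw)$ and $\eps^{-1}(\bv,\bw)_B$ belong to $\mathcal F$.
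\end{enumerate}
\end{lem}

\begin{proof}
Put $f_R:=\|\nabla f\|_{\Omega'(R)}+R^{-1}\|f\|_{\Omega'(R)}$. On $\Omega'(R)$ we use $H^1\subset L^\infty$ in the polar angle of $(x,z)$, and $H^2\subset L^\infty$ in the variables $(t,y,\ln\rho)$. With $B'(R):=B\cap\overline{\Omega'(R)}$ this gives
\[ \|fh\|_{\Omega'(R)}\lesssim f_R\|h\|^{(2)}_{\Omega'(R)},\qquad\|f\bv\|_{B'(R)}\lesssim f_R\|\bv\|^{(2)}_{B'(R)},\qquad\sup_{\Omega'(R)}|f|\lesssim\sum_{|\alpha|\le2}(Z^\alpha f)_R . \]
The same holds away from $\Gamma$, with a normal variable in place of the angle. For $R\ge\eps$ we have $f_R\lesssim\|f\|_\rs$. For $R<\eps$ we compare the means of $f$ over the cross-sections of consecutive shells and find
\[ f_R\lesssim\|f\|_\rs+\sum_{R\le R'\le\eps,\ R'\text{ dyadic}}\|\nabla f\|_{\Omega(R')}\lesssim(1+\ln(\eps/R))\|f\|_\rs . \]
Interpolation between the orders $0$ and $k$ shows $\|Z^\alpha h\|_{\Omega(R)}\lesssim(R/\eps)^{\delta/k}\|h\|_{\mathcal L}$ for $|\alpha|<k$. Here we use that a cut-off at scale $R$ is $\cO(1)$ and that $Z$ can be integrated by parts without boundary terms. With $h=\nabla f$ we see that the dyadic sum converges geometrically for $Z^\alpha f$, $|\alpha|<k$. This proves the first statement. The factor $(R/\eps)^{\delta/k}$ also absorbs the logarithm. So for $|\beta|\le k-3$,
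\begin{equation}\label{eq:low}
\|fZ^\beta h\|\lesssim\|f\|_\rs\|h\|_{\mathcal L},\qquad\eps^{-1/2}\|fZ^\beta\bv\|_B\lesssim\|f\|_\rs\|\bv\|_{\mathcal V}.
\end{equation}
On $B\cap\{\rho<\eps\}$ we have used \eqref{eq:sum} and the boundedness of $Z^\beta\bv$.

In the product rule and the chain rule for $Z^\alpha$, $|\alpha|\le k$, all factors but one carry at most $k/2\le k-4$ of the fields $Z$. Such factors are estimated by the first statement or by \eqref{eq:low}. If they come from $\mathcal G$, they are also Lipschitz in time and so act on $\|\Lambda_\kappa^{1/2}\cdot\|_\Sigma$. The seminorms $[\,\cdot\,]$ contain no field $Z$ and only require bounded factors. With Lemma \ref{lem:dual} this proves the second statement.

For the third we integrate $Z^\alpha$ by parts and use \eqref{eq:low} with $f=\bw$. If $\bw$ vanishes outside $\Omega(R)$, then $\|\bw\|_B\lesssim\sqrt R\|\nabla\bw\|$ and $|(hh',\bw)|\lesssim\|h\|_{\Omega(R)}\|h'\|_{\mathcal L}\|\nabla\bw\|$. This gives the bounds for $[F]$.
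\end{proof}

\subsection{Stokes Flow in a Wedge}

We recall the flow of \cite{HS}. Let $(\varrho,\varphi)$ be polar coordinates in a wedge $\{0<\varphi<\vartheta\}$, $\vartheta\in(0,\pi)$, with the wall at $\varphi=0$. Put
\[ f(\varphi)=-c\int_0^\varphi\sin(\varphi-\varphi')\sin(\vartheta-\varphi')\,d\varphi',\qquad\bu=f'\mathbf e_\varrho-f\mathbf e_\varphi,\qquad p=-\frac{c\cos(\vartheta-\varphi)}\varrho . \]
Since $f''+f=-c\sin(\vartheta-\varphi)$, this is a Stokes flow. It vanishes on the wall, and on $\{\varphi=\vartheta\}$ it satisfies $\mathbf T\mathbf n=(c/\varrho)\mathbf n$ and $\bu\cdot\mathbf n=c\sin\vartheta\,G'(\vartheta)$.

Let $A$ be an invertible matrix with columns $A_x,A_y,A_z$, where $A_x,A_y$ are horizontal and $A_z\cdot\mathbf e_3>0$. It maps $\{x>0,z>0\}$ onto a wedge of some angle $\vartheta$. Let $(\bv_0,q_0)(A;x,z)$ be the transform of the above flow under $A$, with $c$ chosen such that $v_0^n=1$ on $\{x=0\}$. Write the transformed dissipation density as $\mathsf C(A)\nabla\bv:\nabla\bw$, and let $\mathbf T_0:=\mathsf C(A)\nabla\bv_0-q_0\mathbf I$. These functions are smooth in $A$ and in $(x,z)\ne0$. The fields $\bv_0$ and $\mathbf T_0$ are divergence free and homogeneous of degree $0$ and $-1$, respectively. Moreover,
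\begin{equation}\label{eq:wedge}
\bv_0=0\ \text{ on }\{z=0\},\qquad v_0^n=1,\quad\mathbf T_0\mathbf n\cdot\bw=\frac{\mu(A)}z\,w^n\ \text{ on }\{x=0\},
\end{equation}
where
\begin{equation}\label{eq:mu}
\mu(A)=\big(|A_y\times A_z|\,(A_z\cdot\mathbf e_3)\,G'(\vartheta)\big)^{-1}.
\end{equation}
Indeed, $\bu\cdot\mathbf n=|A_y\times A_z|^{-1}$ and $\varrho\sin\vartheta=zA_z\cdot\mathbf e_3$ on the free side.

\subsection{An Elliptic Estimate on the Free Surface}

The next lemma bounds the slope on every scale without loss of a power of $L$.

\begin{lem}\label{lem:ell}
Let $\mathsf a$ be a slow and uniformly positive definite tensor on $\Sigma$. Suppose that $\|\bn\phi\|_\Sigma+|g|_\rs\le M$ and
\[ |(\mathsf a\nabla\phi+g,\nabla\zeta)_\Sigma|\le M\big(|\zeta|_{1/2}+\|\sqrt{\eta/r}\,\zeta\|_\Sigma\big)\qquad\text{for all }\zeta\in L^2(\mathbb S;H^1(\Sigma)). \]
Then $|\bn\phi|_\rs\lesssim M$.
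\end{lem}

\begin{proof}
Away from $\Gamma$ this is interior regularity. A cut-off preserves the hypotheses, so we may work on the half cylinder $\{z>0\}$, with $\phi$ and $g$ supported in $\{z\le2\rho_0\}$ and the weighted norm taken over this set. In this proof all norms refer to the half cylinder, and $\|f(z)\|$ is the $L^2$ norm in $(t,y)$.

Let $\Lambda=(1-\partial_y^2)^{1/2}$ and $\Lambda_i=\min\{\Lambda,i\}$. For $\zeta=\Lambda_i\phi$, the summability of $\eta$ and Fourier series in $y$ give
\[ |\zeta|_{1/2}+\|\sqrt{\eta/r}\,\zeta\|\lesssim|\zeta|_{1/2}+\sup_z\|\zeta(z)\|\lesssim\|\Lambda_i^{1/2}\bn\phi\|. \]
The commutators $[\Lambda_i^{1/2},\mathsf a]$ are uniformly bounded on $L^2$. Testing with $\zeta$ and letting $i\to\infty$, we obtain $\|\Lambda^{1/2}\bn\phi\|\lesssim M$. Hence $|\partial_y\phi|_\rs\lesssim M$.

It remains to estimate $f^z$, where $(f^y,f^z):=\mathsf a\nabla\phi+g$. By the Hahn--Banach theorem,
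\[ (f^z,\partial_z\zeta)+(f^y,\partial_y\zeta)=\ell_1(\zeta)+(\ell_2,\zeta),\qquad|\ell_1(\zeta)|\lesssim M|\zeta|_{1/2},\qquad\|\sqrt{r/\eta}\,\ell_2\|\lesssim M, \]
with $\ell_2$ supported in $\{z\le2\rho_0\}$. Thus $\int\|\ell_2(z)\|\,dz+\|\sqrt z\,\ell_2\|\lesssim M$. Let $f_2$ solve $(\partial_z+\Lambda)f_2=-\ell_2$ with $f_2(0)=0$. The energy estimate gives $\sup_z\|f_2(z)\|+\|\Lambda^{1/2}f_2\|\lesssim M$. Expanding $\|\sqrt z\,\ell_2\|^2$ gives
\[ \|\sqrt z\,\partial_zf_2\|^2+\|\sqrt z\,\Lambda f_2\|^2=\|\sqrt z\,\ell_2\|^2+\|\Lambda^{1/2}f_2\|^2\lesssim M^2 . \]
The trace theorem, applied to $f_2(y,\sqrt{x^2+z^2})$, now shows $|f_2|_\rs\lesssim M$.

The difference $f_1=f^z-f_2$ satisfies $\|\Lambda^{1/2}f_1\|\lesssim M$ and
\[ |(f_1,\partial_z\zeta)|=|\ell_1(\zeta)-(f^y,\partial_y\zeta)-(f_2,\Lambda\zeta)|\lesssim M|\zeta|_{1/2} \]
for all $\zeta$, without any boundary condition. So the odd extension of $f_1$ has its $z$-derivative in $L^2H^{-1/2}$, and therefore lies in $L^2H^{1/2}(\mathbb T^1\times\R)$ with norm $\lesssim M$. For odd functions this norm controls $\|f_1/\sqrt z\|$. Hence $|f_1|_\rs\lesssim M$. Finally $\partial_z\phi=(f^z-g^z-\mathsf a^{zy}\partial_y\phi)/\mathsf a^{zz}$, and slow functions are multipliers.
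\end{proof}

\section{Proof of Theorem \ref{Main}}\label{sec:proof}

\subsection{The Approximate Solutions}

For $\sigma\in\R$, let $A_\sigma(t,y)$ be the matrix with columns $\partial_xY$, $\partial_yY$, $\partial_zY+\sigma m\bnu$, evaluated on $\Gamma$. This is $\nabla\Phi_\psi|_\Gamma$ for $\psi=\sigma z$. By \eqref{eq:Y}, its angle is given by $\cot\vartheta=\cot\theta-m\sigma/l$, and $|\mathbf N|=(m\sin\vartheta)^{-1}$. Let $W_\Gamma(\sigma)$ be the value of $W$ on $\Gamma$ at $\bn\phi=(0,0,\sigma)$, and write $\mu(\sigma):=\mu(A_\sigma)$. Then
\[ W_\Gamma=\frac{1-\cos\theta_Y\cos\vartheta}{m\sin\vartheta},\qquad W_\Gamma'=\frac{\cos\theta_Y-\cos\vartheta}l,\qquad W_\Gamma''>0,\qquad\mu=\frac{m\sin\vartheta}{l\,G'(\vartheta)}. \]
We introduce the logarithmic variable $s:=L^{-1}\ln(r/\eps)\in[0,1]$ and define $\sigma=\sigma(s,t,y)$ by
\begin{equation}\label{eq:profile}
G(\vartheta)=(1-s)G(\theta_Y)+sG(\theta).
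\end{equation}
Then $\sigma=0$ for $s=1$, so $\sigma=\cO(|\ln r|/L)$. The law \eqref{eq:Q2} says that $G'(\vartheta)\partial_s\vartheta=V$, that is,
\begin{equation}\label{eq:balance}
W_\Gamma''(\sigma)\,\partial_s\sigma=j\mu(\sigma)\qquad\text{for }t\in[0,T_0].
\end{equation}
With $\chi_\eps:=\chi(\rho)(1-\chi(\rho/\eps))$ we define
\begin{align*}
\psi_A&:=\chi(\rho)z\sigma-\psi_*\int_\Sigma\chi(\rho)z\sigma,\qquad\phi_A:=\psi_A|_\Sigma,\qquad q_A:=LH+\chi_\eps j\,q_0(A_\sigma;x,z),\\
\bv_A&:=\chi_\eps j\,\bv_0(A_\sigma;x,z)+\mathcal J\big(\partial_t\psi_A+K(\psi_A)-\chi_\eps j\big).
\end{align*}
The pressure $q_A$ is needed only on $[0,T_0]$. We have $\int_\Sigma\phi_A=0$, and the last equation in \eqref{eq:weak} holds exactly. Differentiation gives
\[ \psi_A=\cO(z|\ln r|/L),\qquad\nabla\psi_A=\chi(\rho)\sigma\nabla z+\cO(1/L),\qquad\nabla^2\psi_A=\cO(1/(Lr)). \]
Thus $\bn\psi_A$ is slow, and $\nabla\Phi_{\psi_A}=A_\sigma+\cO(\eta)$ for $\rho\le2\rho_0$. Moreover $\chi_\eps$ is slow and $1-\chi_\eps=\cO(\eta)$. By \eqref{eq:c}, the argument of $\mathcal J$ is slow and $\cO(\eta)$. Hence
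\begin{equation}\label{eq:vA}
\bv_A=\cO(1),\qquad\nabla\bv_A=\chi_\eps j\,(\nabla\bv_0)(A_\sigma)+\cO(\eta/r),\qquad\bv_A|_B=\cO(\eps/r),
\end{equation}
and $\|\bv_A\|_{\mathcal V}\lesssim\sqrt L$.

We abbreviate $a:=a_{\psi_A}$ and $\mathsf W:=W''(\bn\phi_A)$. The tensor $\mathsf W$ is slow. By \eqref{eq:Y} and reflection in the normal plane of $\Gamma_t$, the function $W$ is even in $\partial_y\phi$ on $\Gamma$ when $\phi=0$. Therefore, near $\Gamma$,
\begin{equation}\label{eq:Wzz}
\mathsf W^{zz}=W_\Gamma''(\sigma)+\cO(\eta),\qquad\mathsf W^{zy}=\cO(\eta).
\end{equation}
The domains $\Phi_{\psi_A}(\Omega)$ are uniformly Lipschitz, and their bases contain discs of a fixed radius. So Korn's inequality $\|\nabla\bu\|_{L^2}\lesssim\|D_s\bu\|_{L^2}+\|\bu\|_{L^2(\mathrm{base})}$ holds in them with a uniform constant. Since $|\nabla P|\lesssim1/r$, estimate \eqref{eq:hardy} yields
\begin{equation}\label{eq:korn}
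\|\bw\|_\rv^2\lesssim a(\bw,\bw)\lesssim\|\bw\|_\rv^2 .
\end{equation}
The constants in \eqref{eq:hardy} and \eqref{eq:korn} do not depend on $\delta$.

Let $(\mathbf T_1,\mu_1)$ be $(\mathbf T_0,\mu)$ or a derivative of this pair with respect to $A$. For every function $f$, integration by parts and \eqref{eq:wedge} give
\begin{equation}\label{eq:ibp}
\begin{aligned}
(\chi_\eps f\,\mathbf T_1(A_\sigma),\nabla\bw)={}&(\chi_\eps f\mu_1(A_\sigma)/z,w^n)_\Sigma\\
&+\big(\cO(1/r)\nabla f+\cO(\eta/r^2)f,\bw\big)+(\cO(1/r)f,\bw)_B .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:res}
On $[0,T_0]$, the left-hand side of the first equation in \eqref{eq:weak} at $(\psi_A,\bv_A,q_A)$ has the form
\[ F_A(\bw)=(f_1,\nabla\bw)+(f_0,\bw)+(f_\Sigma,w^n)_\Sigma+(f_B,\bw)_B . \]
Here $f_1$, $f_\Sigma$ and $h_A:=\dv\bv_A$ are $\cO(\eta/r)$, $f_0=\cO(\eta/r^2)$, $f_B=\cO(1/r)$, and $\int_\Omega h_A=0$.
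\end{lem}

\begin{proof}
The claims on $h_A$ follow from \eqref{eq:vA} and $\int_\Sigma v_A^n=0$. By \eqref{eq:vA} and \eqref{eq:ibp}, the viscous term and the pressure term add up to $(\chi_\eps j\mu/z-LH,w^n)_\Sigma$, modulo terms of the stated form. On $\Gamma$ we have $s=0$ and $\vartheta=\theta_Y$. So the boundary term in \eqref{eq:firstvar} vanishes, and the capillary term is $L(H_{\phi_A},w^n)_\Sigma$. Now $\bn\phi_A$ and $\partial_y\nabla\phi_A$ are $\cO(|\ln r|/L)$, while $L\partial_z^2\phi_A=\chi_\eps\partial_s\sigma/z+\cO(\eta/r)$. With \eqref{eq:Q1}, \eqref{eq:Wzz} and $|\ln r|\lesssim\eta/r$ we obtain
\[ L(H_{\phi_A}-H)=-\chi_\eps W_\Gamma''(\sigma)\,\partial_s\sigma/z+\cO(\eta/r). \]
The singular terms cancel by \eqref{eq:balance}.
\end{proof}

We extend $f_1,f_0,f_\Sigma,f_B,h_A$ from $[0,T_0]$ to $\mathbb S$ by a fixed linear extension operator in $t$ that is bounded in every $C^i$ norm \cite{Se}. This preserves the above properties. The summability of $\eta$ and \eqref{eq:hardy} then give, for all $\alpha$,
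\begin{equation}\label{eq:res}
|F_A(Z^\alpha\bw)|\lesssim\|\sqrt\eta\,\bw\|_\rv,\qquad\|\eta^{-1/2}Z^\alpha h_A\|\lesssim1,\qquad\|F_A\|_{\mathcal F}+\|h_A\|_{\mathcal L}\lesssim1 .
\end{equation}

\subsection{The Spectral Estimate}

The weight announced in the introduction is
\[ \omega:=\exp\Big(\chi(\rho)\int_s^1\frac{j\,\mu'(\sigma)}{W_\Gamma''(\sigma)}\,ds'\Big). \]
By \eqref{eq:balance} it equals $\mu(0)/\mu(\sigma)$ near $\Gamma$ for $t\in[0,T_0]$. So it is inversely proportional to the resistance of the local wedge. We have $\omega^{\pm1}=\cO(1)$ and $\nabla\omega=\cO(1/(Lr))$. More precisely,
\begin{equation}\label{eq:omega}
L\nabla\omega=-\frac{\chi_\eps\,\omega\,j\mu'(\sigma)}{z\,W_\Gamma''(\sigma)}\,\nabla z+\cO(\eta/r)\qquad\text{on }\Sigma .
\end{equation}

\begin{thm}[Spectral Estimate]\label{thm:spec}
If $J$ is a sufficiently small neighbourhood of $[0,T_0]$, there are $C_1,C_2>0$ such that
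\[ \int_\Sigma\omega\,\mathsf W\bn\phi\cdot\bn\phi\ge C_1\int_\Sigma|\bn\phi|^2-\frac{C_2}L\int_\Sigma\frac{\phi^2}r \]
for all $t$, all small $\eps$ and all $\phi\in H^1(\Sigma)$ with $\int_\Sigma\phi=0$.
\end{thm}

\begin{proof}
Functions $\phi\in H_0^1(\Sigma)$ of mean zero describe variations of $\Sigma_t$ with fixed boundary and volume. By the second variation formula \cite{BdC}, $Q^0_t(\phi):=\int_\Sigma W''(t,\xi,0)\bn\phi\cdot\bn\phi$ is then the integral in \eqref{eq:stab} with $f=\phi/|\mathbf N|$, for $t\in[0,T_0]$. By G\aa rding's inequality $Q_t^0$ is coercive on these functions. By continuity this remains true on $J$ if $J$ is small enough.

Suppose that the claim fails. Then there are $\eps_i\to0$, $t_i\to t$ and $\phi_i$ of mean zero, with $\|\phi_i\|_{H^1}=1$, that violate it for $C_1=1/i$ and $C_2=i$. The left-hand sides are bounded, so $L_i^{-1}\int\phi_i^2/r\to0$. Since $\big|\int\phi_i^2(y,z)\,dy-\int_\Gamma\phi_i^2\big|\lesssim\sqrt z$, we have
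\[ \frac1{L_i}\int_\Sigma\frac{\phi_i^2}r=\int_\Gamma\phi_i^2+O(1/L_i). \]
Hence a weak limit $\phi$ lies in $H_0^1(\Sigma)$. The coefficients $\omega\mathsf W$ are bounded, are uniformly positive in the gradient variables, and converge pointwise to $W''(t,\xi,0)$. Lower semicontinuity gives $Q_t^0(\phi)\le0$, and so $\phi=0$. Then $\phi_i\to0$ in $L^2$, and positivity in the gradient variables forces $\nabla\phi_i\to0$. This is a contradiction.
\end{proof}

\subsection{The Linearized Problem}

We look for a solution of \eqref{eq:weak} in the form
\begin{equation}\label{eq:ansatz}
\hat\psi=\psi_A+\cE\phi,\qquad\hat\bv=\bv_A+\bv+\cK(\phi),\qquad\hat q=q_A+q,
\end{equation}
where $\cK(\phi):=\mathcal J\big(K(\psi_A+\cE\phi)-K(\psi_A)\big)$. From now on $U=(\phi,\bv,q)$ denotes the error, and $\psi:=\cE\phi$. The kinematic condition becomes $v^n=\partial_t\phi$. Let $\cK'$ be the derivative of $\cK$ at $0$. Both $\cK(\phi)$ and $\cK'\phi$ have zero flux through $\Sigma$. We also put
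\[ b(\phi,\bw):=\tfrac d{d\lambda}\big|_{\lambda=0}\,a_{\psi_A+\lambda\psi}(\bv_A,\bw). \]
To obtain a solvable problem on $\mathbb S$, we add damping outside $[0,T_0]$. Let $\tilde\kappa\in C^\infty(\mathbb S)$ vanish on $[0,T_0]$ and have mean value $\kappa$. The linearized problem is
\begin{equation}\label{eq:lin}
\begin{gathered}
a(\bv+\cK'\phi,\bw)+b(\phi,\bw)-(q,\dv\bw)+L(\mathsf W\bn\phi-g,\bn w^n)_\Sigma=F(\bw),\\
\dv(\bv+\cK'\phi)=h,\qquad v^n=(\partial_t+\tilde\kappa)\phi .
\end{gathered}
\end{equation}
The test fields are all $\bw$ with $\|\bw\|_\rv+\|\nabla w^n\|_\Sigma<\infty$, and we always assume $\int_\Omega h=0$. With $\bar q(t)$ the spatial mean of $q$, put
\begin{align*}
\|U\|_0&:=|\bn\phi|_\kappa+L^{-1/2}\big(\|\bv\|_\rv+\|q-\bar q\|\big)+L^{-1}\|q\|,\\
\|(F,g,h)\|_*&:=|g|_\kappa+L^{-1/2}\big(\|F\|_{\rv'}+\|h\|\big).
\end{align*}

\begin{prop}\label{prop:lin}
There is $\kappa\ge1$ such that, for all small $\eps$ and all data with $M:=\|(F,g,h)\|_*<\infty$, problem \eqref{eq:lin} has a unique solution with $\|U\|_0<\infty$. It satisfies $\|U\|_0\lesssim M$.
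\end{prop}

\begin{proof}
Multiplying the unknowns and the data by the periodic function $\exp\int_0^t(\tilde\kappa-\kappa)$, we may assume $\tilde\kappa=\kappa$. This changes the norms by a factor that does not depend on $\eps$. In the rest of the proof the constants are independent of $\kappa$. We call a term \emph{negligible}, and use the symbol $\equiv$ for equality up to such terms, if it is bounded by $CM_\phi\|\bw\|_\rv$, where
\begin{equation}\label{eq:Mphi}
M_\phi:=|\bn\phi|_\rs+\sqrt L\|\bn\phi\|_\Sigma\le\sqrt L\,(L^{-1/2}+\kappa^{-1/2})\,|\bn\phi|_\kappa .
\end{equation}
By \eqref{eq:sum} and \eqref{eq:ext} we have $\|\bn\psi\|_\rs+\|\psi/r\|+\|\phi/\sqrt r\|_\Sigma\lesssim M_\phi$. By \eqref{eq:c}, $\cK'\phi=\mathcal J(c_1\psi+c_2\cdot\nabla\psi)$ with slow coefficients and $c_2=\cO(\rho)$. So \eqref{eq:lift} gives $\|\cK'\phi\|_\rv\lesssim M_\phi$.

\emph{Step 1: The form $b$.} The variation of $\nabla\Phi$ is $\dot A+\cO(\rho)\nabla\psi+\cO(1)\psi$, where $\dot A:=m\bnu\otimes\nabla\psi$. When we differentiate \eqref{eq:a}, every bulk term in which $P$ is differentiated in space has an integrand bounded by
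\[ C\big(|\nabla\bn\psi|+\eta|\bn\psi|/r\big)\big(|\nabla\bw|+|\bw|/r\big). \]
By \eqref{eq:vA}, the integrand on $B$ is bounded by $C|\bn\psi||\bw|/r$. All these terms are negligible by \eqref{eq:hardy} and \eqref{eq:sum}. Using \eqref{eq:vA} once more, we find
\[ b(\phi,\bw)\equiv\big(\chi_\eps j\,D\mathsf C(A_\sigma)[\dot A]\,(\nabla\bv_0)(A_\sigma),\nabla\bw\big). \]
We now introduce the response of the wedge flow to the change of slope,
\[ \bv_1:=\chi_\eps j\,D_A\bv_0(A_\sigma)[\dot A]. \]
Since \eqref{eq:wedge} holds for all $A$, we have $\bv_1|_B=0$ and $v_1^n=0$. Moreover, $\nabla\bv_1$ differs from $\chi_\eps j\,D_A\nabla\bv_0[\dot A]$ by a term of $L^2$ norm $\lesssim|\bn\phi|_\rs$. Hence $\|\dv\bv_1\|\lesssim M_\phi$ and $\|\bv_1\|_\rv\lesssim\sqrt L|\bn\phi|_\rs$. For divergence free $\bw$ we may insert the pressure $D_Aq_0[\dot A]$, and \eqref{eq:ibp} gives
\begin{equation}\label{eq:b}
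a(\bv_1,\bw)+b(\phi,\bw)\equiv(\chi_\eps j\,D_A\mathbf T_0[\dot A],\nabla\bw)\equiv\big(\chi_\eps j\mu'(\sigma)\,\partial_z\phi/z,w^n\big)_\Sigma .
\end{equation}
Here we have used $D\mu(A_\sigma)[\dot A]=\mu'(\sigma)\partial_z\psi$. Indeed, \eqref{eq:mu} does not change with the first column of $A$, and $\mu(A_\sigma+\lambda\bnu\otimes\nabla y)$ is even in $\lambda$ by reflection.

\emph{Step 2: Symmetrization.} For divergence free $\bw$ put $\cM\bw:=\omega\bw-\mathcal B(\nabla\omega\cdot\bw)$. This field is divergence free. By \eqref{eq:hardy},
\[ \|\cM\bw-\omega\bw\|_\rv+\|\bn((\cM\bw)^n-\omega w^n)\|_\Sigma\lesssim L^{-1}\|\bw\|_\rv . \]
The same construction with $1/\omega$ inverts $\cM$ up to $O(1/L)$. So $\cM$ is a bijection of the divergence free test fields. Since $\omega$ is bounded below and $|\nabla\omega|\lesssim1/(Lr)$, estimates \eqref{eq:korn} and \eqref{eq:hardy} give
\begin{equation}\label{eq:aM}
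a(\bw,\cM\bw)\gtrsim\|\bw\|_\rv^2 .
\end{equation}
Let $Q(\phi,\zeta):=(\omega\mathsf W\bn\phi,\bn\zeta)_\Sigma$. The product rule, \eqref{eq:omega} and \eqref{eq:Wzz} show that
\[ L(\mathsf W\bn\phi,\bn(\cM\bw)^n)_\Sigma\equiv LQ(\phi,w^n)-\big(\chi_\eps j\mu'(\sigma)\,\partial_z\phi/z,\omega w^n\big)_\Sigma . \]
The last term cancels the right-hand side of \eqref{eq:b} for the test field $\cM\bw$. We change the unknown to
\[ \tilde\bv:=\bv-\bv_1-\mathcal B\big(h-\dv(\cK'\phi+\bv_1)\big). \]
The argument of $\mathcal B$ has mean zero, so $\tilde v^n=v^n$. Thus \eqref{eq:lin}, restricted to divergence free test fields, is equivalent to
\begin{equation}\label{eq:model}
\begin{gathered}
a(\tilde\bv,\cM\bw)+LQ(\phi,w^n)=\tilde F(\bw)+L(\omega g,\bn w^n)_\Sigma\quad\text{whenever }\dv\bw=0,\\
\dv\tilde\bv=0,\qquad\tilde v^n=(\partial_t+\kappa)\phi ,
\end{gathered}
\end{equation}
with $\tilde F=F_1+\mathsf R\phi$. Here $\mathsf R$ is linear with $\|\mathsf R\phi\|_{\rv'}\lesssim M_\phi$, and
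\[ F_1(\bw)=F(\cM\bw)-a(\mathcal Bh,\cM\bw)+L\big(g,\bn(\cM\bw)^n-\omega\bn w^n\big)_\Sigma . \]
Since $\|g/\sqrt r\|_\Sigma\lesssim\sqrt L|g|_\rs$, we have $\|F_1\|_{\rv'}\lesssim\sqrt LM$.

\emph{Step 3: Solution of \eqref{eq:model} for given $\tilde F$.} Let $\tilde M:=|g|_\kappa+L^{-1/2}\|\tilde F\|_{\rv'}$. Let $\mathcal H$ be the space of pairs $(\phi,\tilde\bv)$ that satisfy the second line of \eqref{eq:model}, with a Hilbert norm equivalent to $\|\tilde\bv\|_\rv+\sqrt L\|\Lambda_\kappa^{1/2}\bn\phi\|_\Sigma$. These conditions imply $\int_\Sigma\phi=0$. Following \cite{K}, for $(\phi',\tilde\bv')\in\mathcal H$ we test with
\[ \bw=\tilde\bv'+\tau|D_t|(\partial_t+\kappa)^{-1}\tilde\bv',\qquad w^n=(\partial_t+\kappa+\tau|D_t|)\phi' . \]
The surface terms are understood as pairings of $H^{1/2}$ and $H^{-1/2}$ in time. Then the left-hand side of \eqref{eq:model} is a bounded bilinear form on $\mathcal H$, and the right-hand side is a functional of norm $\lesssim\sqrt L\tilde M$.

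Take $(\phi',\tilde\bv')=(\phi,\tilde\bv)$. By \eqref{eq:aM}, the first term is at least $c\|\tilde\bv\|_\rv^2$ if $\tau>0$ is a small constant. The form $Q$ is symmetric, its coefficients have bounded time derivatives, and their commutator with $|D_t|^{1/2}$ is bounded on $L^2$. Theorem \ref{thm:spec}, applied to $\phi$ and $|D_t|^{1/2}\phi$, therefore gives
\[ LQ(\phi,w^n)\ge C_1\tau L\|\Lambda_\kappa^{1/2}\bn\phi\|_\Sigma^2-C_2\|\Lambda_\kappa^{1/2}\phi/\sqrt r\|_\Sigma^2-CL\|\bn\phi\|_\Sigma\|\Lambda_\kappa^{1/2}\bn\phi\|_\Sigma . \]
By \eqref{eq:hardy}, the second term is at most $C\kappa^{-1}\|\tilde v^n/\sqrt r\|_\Sigma^2\lesssim\kappa^{-1}\|\tilde\bv\|_\rv^2$ in absolute value. The third is at most $C\kappa^{-1/2}$ times the first. So the form is coercive for large $\kappa$, and the Lax--Milgram lemma gives a unique solution in $\mathcal H$, of norm $\lesssim\sqrt L\tilde M$. Trigonometric polynomials in $t$ are dense both in $\mathcal H$ and among the divergence free test fields, and they correspond to each other under $\tilde\bv'\mapsto\bw$. Hence this is the unique solution of \eqref{eq:model} in $\mathcal H$.

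Now let $\zeta\in L^2(\mathbb S;H^1(\Sigma))$. We test with $\bw=(1-\mathcal B\dv)\mathcal J\cE\zeta$, for which $w^n=\zeta-\psi_*\int_\Sigma\zeta$. By \eqref{eq:lift},
\[ |(\omega\mathsf W\bn\phi-\omega g,\bn\zeta)_\Sigma|\lesssim\tilde M\big(|\zeta|_{1/2}+L^{-1/2}\|\zeta/\sqrt r\|_\Sigma\big). \]
Since $\eta\ge1/L$ and $|\phi|_\rs\lesssim\|\bn\phi\|_\Sigma\lesssim\tilde M$, Lemma \ref{lem:ell} applies. Altogether,
\[ |\bn\phi|_\kappa+L^{-1/2}\|\tilde\bv\|_\rv\lesssim\tilde M . \]

\emph{Step 4: Conclusion.} By \eqref{eq:Mphi}, the term $\mathsf R\phi$ is a perturbation of norm $\lesssim L^{-1/2}+\kappa^{-1/2}$. For large $\kappa$ and $L$, a Neumann series gives a unique solution of \eqref{eq:model} with $\tilde F=F_1+\mathsf R\phi$, and the bounds for $\phi$ and $\bv$. Finally, we define $q$ by requiring \eqref{eq:lin} for all $\bw=\mathcal Bf$, $f\in L^2$. Then \eqref{eq:lin} holds for every test field, because $\bw-\mathcal B\dv\bw$ is divergence free. We obtain $\|q\|\lesssim LM$. If $\int_\Omega f=0$, the surface term is absent, and this gives $\|q-\bar q\|\lesssim\sqrt LM$.
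\end{proof}

\subsection{Higher Regularity}\label{sec:reg}

From now on $\kappa$ is fixed. We put
\begin{align*}
\|U\|_{\mathbb X}&:=\|U\|_0^{(k)}+\|\bn\phi\|_{\mathcal G}+L^{-1/2}\|\bv\|_{\mathcal V},\\
\|(F,g,h)\|_{\mathbb Y}&:=\|g\|_{\mathcal G}+L^{-1/2}\big(\|F\|_{\mathcal F}+\|h\|_{\mathcal L}\big).
\end{align*}

\begin{prop}\label{prop:reg}
If $\delta$ is small enough, the solution of \eqref{eq:lin} satisfies
\begin{equation}\label{eq:reg}
\|U\|_0^{(k)}\lesssim\|(F,g,h)\|_*^{(k)},\qquad\|U\|_{\mathbb X}\lesssim\|(F,g,h)\|_{\mathbb Y}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Tangential derivatives.} The flow of a field $Z$ preserves $\mathbb S\times\overline\Omega$ and its faces. We let it act on $\bv$ and $\bw$ by the Piola transformation, on $\phi$ and $h$ as on densities, and on $q$ by composition. This leaves invariant the pressure term, the divergence, the mean value conditions and the relation $v^n=(\partial_t+\kappa)\phi$; as before we may take $\tilde\kappa=\kappa$. So a difference quotient of $U$ solves \eqref{eq:lin}. Its data are the difference quotients of $(F,g,h)$, together with those of the coefficients of $a,b,\cK',\mathsf W$ and of $\cE$, applied to the transported solution.

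The difference quotients of the coefficients obey the same $\cO$-bounds as the coefficients, and those of $\cE$ obey \eqref{eq:ext}. These bounds alone imply
\[ |a(\bv+\cK'\phi,\bw)|+|b(\phi,\bw)|\lesssim\sqrt L\|U\|_0\|\bw\|_\rv,\qquad L^{-1/2}\|\cK'\phi\|_\rv+|\mathsf W\bn\phi|_\kappa\lesssim\|U\|_0 . \]
Hence the additional data have norm $\lesssim\|U\|_0$, and Proposition \ref{prop:lin} bounds the difference quotients. The generator of the action differs from $Z$ by a smooth multiplier. The first estimate in \eqref{eq:reg} follows by induction on the order.

\emph{Step 2: The equations below the slip length.} Let $M:=\|(F,g,h)\|_{\mathbb Y}$ and $M_R:=\sqrt LM(R/\eps)^\delta$. By Step 1, we only have to estimate the seminorms $[\,\cdot\,]$, and only for $R\le\rho_0\eps$. Let $\bw$ vanish outside $\Omega(R)$. The scaled Poincar\'e and trace inequalities give
\begin{equation}\label{eq:aloc}
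|a(\mathbf f,\bw)|\lesssim\big(\|\nabla\mathbf f\|_{\Omega(R)}+\eps^{-1}\|\mathbf f\|_{\Omega(R)}\big)\|\nabla\bw\| .
\end{equation}
In $\Omega(R)$ the field $\bv_A$ is a multiple of $\partial_x$, and $P\partial_x=\partial_xY(x-\hat\psi,\xi)$ does not depend on $\nabla\hat\psi$. So the bulk integrand of $b(\phi,\bw)$ is bounded by $C\eps^{-1}\big(|\bn\psi|(|\nabla\bw|+|\bw|/\eps)+|\nabla^2\psi||\bw|\big)$. Also $|\nabla\cK'\phi|+\eps^{-1}|\cK'\phi|\lesssim\eps^{-1}|\bn\psi|+\rho|\nabla^2\psi|$. With \eqref{eq:sum} and \eqref{eq:L4} we deduce
\begin{equation}\label{eq:loc}
|a(\bv,\bw)-(q,\dv\bw)+L(\mathsf W\bn\phi-g,\bn w^n)_\Sigma|\lesssim M_R\|\nabla\bw\|,\qquad\|\dv\bv\|_{\Omega(R)}\lesssim M_R .
\end{equation}

\emph{Step 3: The velocity.} Let $\nabla'$ and $\dv'$ act in $(x,z)$. Let $\mathcal B_R$ be Bogovskii's operator on the quarter disc of radius $R$, applied for each $(t,y)$. Its norm from $L^2$ to $\dot H_0^1$ does not depend on $R$. Let $\bar v^y(t,y)$ be the mean of $v^y$ over the cross-section of $\Omega'(R)$, and put
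\[ \bv':=\bv+(\cE v^n)\,\partial_x-\bar v^y\partial_y . \]
This field is tangent to both faces, and its $y$-component has mean zero on the cross-sections of $\Omega'(R)$. Thus $\|\bv'\|_{\Omega'(R)}\lesssim R\|\nabla'\bv'\|_{\Omega'(R)}$. Since $v^n=(\partial_t+\kappa)\phi$, Step 1 and \eqref{eq:L4} show that the $L^2$ norms over $\Omega(R)$ of
\[ \nabla(\bv'-\bv),\qquad\bv,\qquad\bv',\qquad\partial_y\bv',\qquad R\nabla'\partial_y\bv' \]
are all $\lesssim\sqrt{L\eps R}\,M\le\eps M_R$. Let $\chi_R(\rho)$ be a standard cut-off function between $R/2$ and $R$, and let
\[ \bw:=\chi_R\bv'-\mathcal B_R\dv'(\chi_R\bv'). \]
Then $w^n=0$ and $\dv\bw=\chi_R\partial_yv'^y$. Hence $|(q,\dv\bw)|\lesssim LM\sqrt{L\eps R}\,M\lesssim M_R^2$, because $\delta\le\frac14$. The preceding bounds also give
\[ \|\nabla(\bw-\bv)\|_{\Omega(R)}+\eps^{-1}\|\bw-\bv\|_{\Omega(R)}\lesssim\|\nabla\bv\|_{\Omega'(R)}+M_R . \]
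We apply \eqref{eq:korn}, \eqref{eq:aloc} and \eqref{eq:loc} to $a(\bw,\bw)=a(\bv,\bw)+a(\bw-\bv,\bw)$. For $I(R):=\|\nabla\bv\|_{\Omega(R)}^2$ the result is
\[ I(R)\le C_0\big(I(R)-I(R/2)\big)+CM_R^2, \]
with $C_0>1$ independent of $\eps$ and $\delta$. We require $1-1/C_0<2^{-2\delta}$. Iteration from $I(\rho_0\eps)\lesssim LM^2$ then yields $I(R)\lesssim M_R^2$.

\emph{Step 4: The pressure.} Let $q_R(t,y)$ be the mean of $q$ over the cross-section of $\Omega(R)$. We test \eqref{eq:loc} with $\bw=\mathcal B_R(q-q_R)$. Since $\|\partial_y\bw\|\lesssim R\|\partial_yq\|\lesssim M_R$, we obtain $\|q-q_R\|_{\Omega(R)}\lesssim M_R$. Therefore $\|q\|_{\Omega(R/2)}\le\frac12\|q\|_{\Omega(R)}+CM_R$. As $\|q\|_{\Omega(\eps)}\lesssim(\sqrt L+\eps L)M$, it follows that $\|q\|_{\Omega(R)}\lesssim M_R$.

\emph{Step 5: The slope.} Let $\mathsf f=(\mathsf f^0,\mathsf f^y,\mathsf f^z):=\mathsf W\bn\phi-g$, and let $f$ be smooth and vanish for $\rho\ge R$. By \eqref{eq:loc} with $\bw=-f\partial_x$ and by Steps 3 and 4, we have $|(\mathsf f,\bn f)_\Sigma|\lesssim L^{-1}M_R\|\nabla f\|$. Moreover $\|f\|_\Sigma\lesssim\sqrt R\|\nabla f\|$, and $\|\mathsf f\|_\Sigma+\|\partial_y\mathsf f\|_\Sigma\lesssim M$ by Step 1. Consequently,
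\[ |(\mathsf f^z,\partial_yf)_\Sigma|+|(\mathsf f^z,\partial_zf)_\Sigma|\lesssim M(R/\eps)^\delta\|\nabla f\|, \]
and \eqref{eq:dual} gives $[\nabla\cE\mathsf f^z]\lesssim M$. The same holds for $\phi$ and $\partial_y\phi$ in place of $\mathsf f^z$, because their gradients are bounded in $L^2$. Finally, $\partial_z\phi$ is the trace of a combination of $\cE\mathsf f^z$, $\cE g^z$, $\cE\phi$ and $\cE\partial_y\phi$ with slow coefficients. By \eqref{eq:L4} and Lemma \ref{lem:dual}, $[\nabla\cE\partial_z\phi]\lesssim M$.
\end{proof}

\subsection{The Proof of the Main Result}\label{sec:end}

\emph{Existence.} With the notation \eqref{eq:ansatz}, the nonlinear remainder $\mathcal N(U)=(N_1,N_2,N_3)$ is given by
\begin{align*}
N_1&:=a(\bv_A+\bv+\cK'\phi,\cdot)+b(\phi,\cdot)-a_{\hat\psi}(\hat\bv,\cdot),\\
N_2&:=W'(\bn\phi_A)+\mathsf W\bn\phi-W'(\bn\phi_A+\bn\phi),\\
N_3&:=\dv(\cK'\phi-\cK(\phi)).
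\end{align*}
Note that $\int_\Omega N_3=0$. If $U$ solves \eqref{eq:lin} with the data
\begin{equation}\label{eq:fix}
(F,g,h)=-(F_A,0,h_A)+\mathcal N(U),
\end{equation}
then \eqref{eq:ansatz} solves \eqref{eq:weak} on $[0,T_0]$.

Let $\|U\|_{\mathbb X}$ be less than a small constant. By Lemmas \ref{lem:dual} and \ref{lem:prod}, $\bn\psi$ is then uniformly small, and $\mathsf c,\mathsf c_B,P,K(\hat\psi)\in\mathcal S$ and $W'\in\mathcal G$ depend smoothly on $U$, with bounded derivatives. We have
\[ a_{\hat\psi}(\hat\bv,\bw)=\big(\mathsf c\nabla(P\hat\bv),P\nabla\bw+(\nabla P)\bw\big)+\eps^{-1}(\mathsf c_B\hat\bv,\bw)_B, \]
where $\mathsf c\nabla(P\hat\bv)$ and $\nabla P$ lie in $\mathcal L$. By Lemma \ref{lem:prod}, the operator $\hat\bv\mapsto a_{\hat\psi}(\hat\bv,\cdot)$ from $\mathcal V$ to $\mathcal F$ depends on $U$ in the same way. So does $L^{-1/2}\hat\bv\in\mathcal V$. Hence $\mathcal N$ has a second derivative that is bounded uniformly in $\eps$. Since $\mathcal N(0)=0$ and $D\mathcal N(0)=0$,
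\[ \|\mathcal N(U)-\mathcal N(U')\|_{\mathbb Y}\lesssim(\|U\|_{\mathbb X}+\|U'\|_{\mathbb X})\|U-U'\|_{\mathbb X}. \]
By \eqref{eq:res}, $\|(F_A,0,h_A)\|_{\mathbb Y}\lesssim L^{-1/2}$. Proposition \ref{prop:reg} and the contraction principle now give a solution of \eqref{eq:lin}, \eqref{eq:fix} with
\begin{equation}\label{eq:half}
\|U\|_{\mathbb X}\lesssim L^{-1/2},\qquad\|\mathcal N(U)\|_{\mathbb Y}\lesssim L^{-1}.
\end{equation}

By Lemma \ref{lem:prod}, $\Phi_{\hat\psi}$ is a $C^1$ family of $C^1$ diffeomorphisms up to the boundary, and $P\hat\bv\in\mathcal V$ is continuous. We put $\Omega_t^\eps:=\Phi_{\hat\psi}(\Omega)$ and transform $(\hat\bv,\hat q)$ back to $(\bu,p)$. Then $(\bu,p)(t)\in H^1\times L^2$, and $|\Omega_t^\eps|=|\Omega_t|$ because $\int_\Sigma(\phi_A+\phi)=0$. Away from $\Gamma$ the function $\hat\psi$ is of class $C^{k-2}$ in space. Local regularity for the Stokes system with traction or Navier conditions shows that \eqref{eq:S1}--\eqref{eq:S3} hold classically there. Finally, we test \eqref{eq:weak} with $\bw=\chi(\rho/R)\zeta(t,y)\partial_x$ and let $R\to0$. The first two terms tend to zero, since $a_{\hat\psi}(\hat\bv,\cdot)\in\mathcal F$, $\hat q\in L^2$ and $\|\nabla\bw\|$ is bounded. The third tends to $L\iint_\Gamma W^z\zeta$. Thus $W^z=0$ on $\Gamma$, which is \eqref{eq:S4}.

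\emph{Improvement of the rate.} We claim that
\begin{equation}\label{eq:rate}
|\bn\phi|_\rs^{(k)}\lesssim L^{-1}.
\end{equation}
To prove this we use the weights in \eqref{eq:res} to turn the residual into a surface force. Let $(\bv_c,q_c)$ solve the stationary problem
\[ a(\bv_c,\bw)-(q_c,\dv\bw)=-F_A(\bw)\ \text{ whenever }w^n=0,\qquad\dv\bv_c=-h_A,\quad v_c^n=0,\quad\bar q_c=0 . \]
By \eqref{eq:korn} and the properties of $\mathcal B$, this problem is uniquely solvable, and $\|\bv_c\|_\rv+\|q_c\|$ is bounded by the $\rv'$ and $L^2$ norms of the data, with a constant independent of $\delta$. Let $\varpi:=\eta^{-1/2}$, so that $|\nabla\varpi|\le C\delta\varpi/r$. By \eqref{eq:hardy} and \eqref{eq:res}, the pair $(\varpi\bv_c,\varpi q_c)$ solves the same equations with data of norm at most
\[ C+C_3\delta\big(\|\varpi\bv_c\|_\rv+\|\varpi q_c\|\big), \]
where $C_3$ does not depend on $\delta$. The mean of $\varpi q_c$ is bounded in $L^2(\mathbb S)$, because $\varpi\le r^{-\delta/2}$. We now fix $\delta$ so small that the second term can be absorbed. Differentiating the equations as in Step 1 of Proposition \ref{prop:reg} and repeating the argument, we find
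\[ \|\varpi Z^\alpha\bv_c\|_\rv+\|\varpi Z^\alpha q_c\|\lesssim1\qquad\text{for all }\alpha . \]
The functional $-F_A(\bw)-a(\bv_c,\bw)+(q_c,\dv\bw)$ depends only on $w^n$, and we denote it by $\ell(w^n)$. It is bounded, with its $Z$-derivatives, by $C\|\sqrt\eta\,\bw\|_\rv$. So \eqref{eq:lift} gives
\[ |\ell(Z^\alpha\zeta)|\lesssim|\zeta|_{1/2}+\|\sqrt{\eta/r}\,\zeta\|_\Sigma\lesssim\|\bn\zeta\|_\Sigma . \]
Define $\phi_c$ by $(\bn\phi_c,\bn\zeta)_\Sigma=\ell(\zeta)$ for all $\zeta$. Lemma \ref{lem:ell}, applied inductively to the differentiated equation, gives $|Z^\alpha\bn\phi_c|_\rs\lesssim1$ for all $\alpha$. Hence $|\bn\phi_c|_\kappa^{(k)}\lesssim1$. Now $(\phi,\bv-\bv_c,q-q_c)$ solves \eqref{eq:lin} with the data $(0,L^{-1}\bn\phi_c,0)+\mathcal N(U)$. The first estimate in \eqref{eq:reg} and \eqref{eq:half} prove \eqref{eq:rate}.

\emph{The estimates of the theorem.} By \eqref{eq:rate} and Sobolev's embedding, $\phi$ and its derivatives in $(t,y)$ up to order $n$ are bounded by $C/L$ on $\overline\Sigma$. Moreover $|\phi_A|\lesssim1/L$ and $\phi_A|_\Gamma=0$. This proves \eqref{eq:main1} with $\gamma=Y|_\Gamma$ and $\gamma^\eps=\Phi_{\hat\psi}|_\Gamma$.

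Let $X=\Phi_{\hat\psi}(0,y,z)$ be as in the second part of the theorem, with $d_0$ small. Then $z$ is comparable to $d$, and so $s=L^{-1}\ln(d/\eps)+O(1/L)$. Since $z\gtrsim\eps$, estimate \eqref{eq:rate} and Sobolev's embedding in $(t,y,\ln z)$ give $|\nabla\phi|\lesssim1/L$ at this point. Thus $\partial_y\Phi_{\hat\psi}$ and $\partial_z\Phi_{\hat\psi}$ differ from the corresponding columns of $A_\sigma$ by $O(d+1/L)$. By \eqref{eq:profile} and \eqref{eq:Q2},
\[ G(\vartheta^\eps)=G(\theta_Y)+sV(t,y)+O(d+1/L). \]
Since $V^\eps=V(t,y)+O(d+1/L)$ by \eqref{eq:main1}, we obtain \eqref{eq:main2}. The proof of Theorem \ref{Main} is complete.\qed

\begin{rem}
The stability condition \eqref{eq:stab} enters only through Theorem \ref{thm:spec}, and no sign of $V$ is needed. On the other hand, we use throughout that the angles in \eqref{eq:profile} stay in a compact subset of $(0,\pi)$. The proof therefore does not cover complete wetting, $\theta_Y=0$, nor the deposition of a film by a receding contact line, where $\theta\to0$.
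\end{rem}

\end{document}
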